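\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\hW}{\widehat W}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}

\title{The Multiplicative Noise Transition has a\\ Varying Critical Exponent at Weak Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a diffusing and saturating population on $\Z^d$ whose growth rate
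fluctuates in space and time. This is the basic model of the multiplicative
noise universality class. We find the exponent with which the stationary
density vanishes at the extinction threshold, everywhere in the weak disorder
phase of the associated directed polymer. It equals $1/(\min\{q,p^*\}-1)$, where
$q$ is the order of the saturation and $p^*$ is the tail index of the partition
function. Hence the mean-field exponent is correct only as long as $p^*\ge q$.
For quadratic saturation and $p^*>1+2/d$ we obtain the density up to constant
factors. At strong disorder, in every dimension, we bound it between two powers
of the distance to the threshold.
\end{abstract}

\section{Introduction}

In each generation, the population that we consider spreads to the neighbouring
sites of $\Z^d$, is multiplied by a random factor, and is then reduced by
competition. Its density $u_n(x)$ at time $n$ and site $x$ obeys
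\begin{equation}\label{model}
u_n(x)=f(v_n(x)),\qquad v_n(x)=e^{r}\,w(n,x)\,Du_{n-1}(x).
\end{equation}
Here $Dh(x)=\frac1{2d}\sum_{y\sim x}h(y)$, the growth rate $r\in\R$ is the
control parameter, and
\[
w(n,x)=\exp\{\beta\eta(n,x)-\lambda(\beta)\},\qquad
\lambda(\beta)=\log\E e^{\beta\eta(n,x)} .
\]
The variables $\eta(n,x)$ are i.i.d.\ and non-constant under $\PP$, the
function $\lambda$ is finite on $\R$, and $\beta>0$ is the strength of the
noise. The saturation $f:[0,\infty)\to[0,1]$ is concave and non-decreasing, with
$f(0)=0$ and $f'(0)=1$. We assume that the {\bf loss}
\[
g(v)=v-f(v)
\]
has an {\bf order} $q\in(1,\infty]$: either $g(v)\asymp v^q$ as $v\downarrow0$,
or $q=\infty$ and $g$ vanishes near $0$. The logistic laws $f(v)=1-e^{-v}$ and
$f(v)=v/(1+v)$ have $q=2$. The choice $f(v)=\min\{v,1\}$ has $q=\infty$, and
then $\log u_n$ is a Kardar--Parisi--Zhang (KPZ) interface pushed against a
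hard wall.

Start from $u_0\equiv1$. The law of $u_n$ decreases to the largest invariant
measure, and $\rho_n=\E u_n(0)$ decreases to its density
\[
\rho(r)=\lim_{n\to\infty}\rho_n .
\]
This order parameter is non-decreasing in $r$ and vanishes below a threshold
$r_c$. The problem is to find the exponent $b$ such that
\[
\rho(r)=(r-r_c)^{b+o(1)}\qquad\text{as } r\downarrow r_c .
\]

In physics, this transition defines the multiplicative noise universality class
\cite{GMT96,TGM97,MH98,GeM99}, which also describes nonequilibrium wetting
\cite{HLMP97} and the synchronization of extended chaotic systems \cite{AP02}.
Grinstein, Mu\~noz and Tu \cite{GMT96} predicted two regimes. For $d>2$ and weak
noise, $r_c=0$ and the exponents take their mean-field values, so that
$b=1/(q-1)$. Otherwise the transition is governed by the strong coupling KPZ
fixed point. On the complete graph, self-consistent computations give in
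addition a regime where $b$ depends on the noise \cite{B02,MCC05,OK20}. Whether
such computations say anything about finite dimensions is questioned in
\cite{MCC05}.

The rigorous results concern the existence and the location of the transition;
see for instance \cite{KKMS23} for an equation on the circle. On the lattice they
involve the directed polymer. Let $P^x$ be the law of the simple random walk
$\omega$ started at $x$, let $P=P^0$, and put
\[
W_n=P\Big[\prod_{j=1}^n w(j,\omega_j)\Big],\qquad
\psi=-\lim_{n\to\infty}\frac1n\E\log W_n\ge0 .
\]
The martingale $W_n$ has a limit $W_\infty$. One speaks of {\bf weak disorder}
if $W_\infty>0$ a.s., and of {\bf strong disorder} if $W_\infty=0$ a.s. The two
phases are separated by a critical value $\beta_c$, which is positive exactly
when $d\ge3$ \cite{CY06}. Strong disorder is equivalent to $\psi>0$
\cite{CV06,L10,JL24,JL25b}. For suitable $f$, the density $\rho(r)$ is the
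survival probability of a branching random walk (Section \ref{sec:bern}), and
for such processes the threshold is known.

\begin{known}[\cite{CY11,GM13}]
Under mild integrability conditions, a branching random walk in an i.i.d.\
space-time environment, with mean offspring numbers $e^rw(n,x)$, survives with
positive probability if and only if $r>\psi$.
\end{known}

This gives no rate, and we are not aware of a rigorous determination of $b$ on an
infinite lattice. Our answer is expressed by the tail index in the next theorem,
due to Junk and Lacoin. We write
$\hW_n(x)=P[\prod_{j=1}^n w(j,\omega_j);\,\omega_n=x]$.

\begin{known}[\cite{JL25a}]\label{thm:tail}
Assume weak disorder, and let $p^*=\inf\{p>0:\sup_n\E W_n^p=\infty\}$. Then
$1+2/d\le p^*<\infty$ and, as $A\to\infty$,
\[
\PP(W_\infty>A)\asymp\PP\Big(\sup_{n,x}\hW_n(x)>A\Big)\asymp A^{-p^*}.
\]
\end{known}

The main result of this paper gives $b$ in the whole weak disorder phase.

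\begin{theorem}\label{thm:main}
Assume weak disorder. Then $\rho(r)>0$ if and only if $r>0$, and
\[
\lim_{r\downarrow0}\frac{\log\rho(r)}{\log r}=\frac1{\min\{q,p^*\}-1}.
\]
\end{theorem}

Thus the mean-field exponent is correct exactly when $p^*\ge q$. For logistic
saturation this is the range $\beta\le\beta_2$, where $\beta_2$ is the threshold
for $L^2$-boundedness of $W_n$. Beyond it the exponent depends on the noise, and
it reaches $d/2$ at $\beta_c$; see Section \ref{sec:bern}. For the hard wall,
$b=1/(p^*-1)$ however small $\beta$ is.

The asymptotics can often be made precise up to constants. When $q\le2$, the
next statement covers every $p^*>1+2/d$.

\begin{theorem}\label{thm:sharp}
Assume weak disorder. As $r\downarrow0$,
\[
\rho(r)\asymp
\begin{cases}
r^{1/(q-1)} & \text{if } q<p^*,\\
\big(r/\log(1/r)\big)^{1/(q-1)} & \text{if } 1+2/d<p^*=q\le2,\\
r^{1/(p^*-1)} & \text{if } 1+2/d<p^*<\min\{q,2\}.
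\end{cases}
\]
\end{theorem}

At strong disorder we do not determine $b$, nor do we prove that it exists. We
show that the density stays between two powers, in every dimension.

\begin{theorem}\label{thm:strong}
Assume $d\ge1$ and $\psi>0$, and let $\theta=\min\{q-1,1\}$. Then $\rho(r)=0$
for $r\le\psi$, and there are $c,C>0$ such that, for $0<\delta\le1/2$,
\[
c\,\bigg(\frac{\delta^{2d+1}}{\log^d(1/\delta)}\bigg)^{1/\theta}
\le\rho(\psi+\delta)\le C\delta .
\]
\end{theorem}

The value of $b$ in Theorem \ref{thm:main} comes from a balance. A flat density
$s$ gains $rs$ per unit time and should lose about $\E g(sW_\infty)$. Equating
the two is the analogue of the self-consistency equation in \cite{B02,MCC05}. On
the lattice, each of the two inequalities meets an obstacle. The population
might gather in islands, where it loses much more than a flat profile does. We
exclude this by a block construction. Since second moments are not available,
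its input is a comparison of martingale brackets, as in \cite{CY06,L25}. In the
other direction, saturation might suppress the very peaks that produce the tail
of $W_\infty$. We exclude this by subadditivity and a maximal inequality, and,
for Theorem \ref{thm:sharp}, by estimating how much the removed mass would have
contributed later. Theorem \ref{thm:strong} uses a balance for $\E\log u_n$
instead.

Section \ref{sec:not} collects notation and the results that we quote. The lower
bounds at weak disorder are proved in Section \ref{sec:lower}. Theorems
\ref{thm:main}, \ref{thm:sharp} and \ref{thm:strong} are completed in Sections
\ref{sec:upper}, \ref{sec:sharp} and \ref{sec:strong}. Section \ref{sec:bern}
describes the whole phase diagram for a branching random walk in a Bernoulli
environment.

\section{Notations and known facts}\label{sec:not}

Constants $c,C>0$ may depend on $d$, $\beta$, $f$ and the law of $\eta$, but not
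on $r$. The letter $w$ alone denotes an independent copy of $w(1,0)$. We put
$\cG_n=\sigma(\eta(k,x):k\le n,\,x\in\Z^d)$ and, for $k\le n$,
\[
\hW(k,y;n,x)=P^y\Big[\prod_{j=1}^{n-k}w(k+j,\omega_j);\ \omega_{n-k}=x\Big].
\]
At weak disorder, $W_n=\E[W_\infty|\cG_n]$ \cite[Proposition 3.1]{CY06}, and
\begin{equation}\label{overlap}
\sum_{n\ge1}\sum_x\big(D\hW_{n-1}(x)\big)^2<\infty\qquad\text{a.s.}
\end{equation}
Indeed, the $n$-th term is $W_{n-1}^2$ times the replica overlap, which is
summable by \cite[Theorem 2.1]{CSY03}. For all $d$ and $\beta$,
\cite[Section 6]{LW09} gives
\begin{equation}\label{conc}
\E\exp\{t(\log W_n-\E\log W_n)\}\le e^{Cnt^2},\qquad 0\le t\le 1/2 .
\end{equation}
The following special case of a theorem of Junk is needed only in Section
\ref{sec:sharp}.

\begin{known}[\cite{J23}]\label{thm:llt}
Assume weak disorder and $1+2/d<p<\min\{p^*,2\}$. Then
$\E\hW_n(x)^p\le C\,P(\omega_n=x)^p$ for all $n\ge1$ and $|x|\le n^{2/3}$.
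\end{known}

The loss $g$ is convex and non-decreasing. It satisfies
\begin{equation}\label{gbound}
(v-1)^+\le g(v)\le C_p\,v^p\qquad\text{for every finite }p\in[1,q],
\end{equation}
and $g(v)\asymp\min\{v^q,v\}$ on $(0,\infty)$ if $q<\infty$.

Let $\Phi_n(h)$ be the solution $u_n$ of \eqref{model} with $u_0=h\ge0$. By
induction on $n$, the map $h\mapsto\Phi_n(h)(x)$ is non-decreasing, concave and
subadditive, and it is non-decreasing in $r$. The linear equation with the same
initial condition has the solution
\begin{equation}\label{linear}
V_n(x)=e^{rn}\sum_yh(y)\hW(0,y;n,x)
=e^{rn}w(n,x)\,P^x\Big[h(\omega_n)\prod_{j=1}^{n-1}w(n-j,\omega_j)\Big].
\end{equation}
Since $V_n-u_n=e^rw(n,\cdot)D(V_{n-1}-u_{n-1})+g(v_n)$, we have
\begin{equation}\label{duhamel}
V_n(x)-u_n(x)=\sum_{k=1}^n\sum_y e^{r(n-k)}g(v_k(y))\,\hW(k,y;n,x).
\end{equation}
The term $k=n$ equals $v_n(x)-u_n(x)$, so that $u_n\le v_n\le V_n$. We write
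$Y_n$ for $V_n$ when $r=0$ and $h\equiv1$. By \eqref{linear}, $Y_n(x)$ has the
law of $wW_{n-1}$ for $n\ge1$.

\begin{lemma}\label{lem:Psi}
Assume weak disorder and put $\Psi(s)=\E g(swW_\infty)$. Then
$\E g(sY_n(x))\le\Psi(s)$ for all $n\ge0$. As $s\downarrow0$,
\[
\Psi(s)\asymp s^{\min\{q,p^*\}}\ \text{ if }q\ne p^*,\qquad
\Psi(s)\asymp s^{q}\log(1/s)\ \text{ if }q=p^* .
\]
\end{lemma}

\begin{proof}
The first claim is Jensen's inequality. Since $w$ has all moments, Theorem
\ref{thm:tail} gives $\PP(wW_\infty>A)\asymp A^{-p^*}$. It remains to integrate
against this tail, using $g(v)\asymp\min\{v^q,v\}$ if $q<\infty$, and
$(v-1)^+\le g(v)\le v\one_{v\ge c}$ if $q=\infty$.
\end{proof}

\section{Survival at weak disorder}\label{sec:lower}

We show here that the population sustains any density for which the growth
clearly exceeds the loss.

\begin{proposition}\label{prop:lower}
Assume weak disorder. There is $c>0$ such that, for all small $r>0$ and all
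$s\in(0,1]$,
\[
\Psi(s)\le crs\quad\Longrightarrow\quad\rho(r)\ge cs .
\]
\end{proposition}

\begin{remark}\label{rem:lower}
By Lemma \ref{lem:Psi}, it follows that for small $r>0$
\begin{equation}\label{lower}
\rho(r)\ge
\begin{cases}
c\,r^{1/(\min\{q,p^*\}-1)} & \text{if }q\ne p^*,\\
c\,\big(r/\log(1/r)\big)^{1/(q-1)} & \text{if }q=p^*.
\end{cases}
\end{equation}
These are all the lower bounds in Theorems \ref{thm:main} and \ref{thm:sharp}.
\end{remark}

For a measurable function $F$ of the path, let
$W_n(F)=P[F\prod_{j=1}^nw(j,\omega_j)]$. The next lemma is proved by the bracket
argument of \cite[Section 5]{CY06}; see also \cite{L25}. What matters for us is
its uniformity in $F$.

\begin{lemma}\label{lem:bracket}
Assume weak disorder. For every $a>0$,
\[
\lim_{m\to\infty}\ \sup_{n\ge m}\ \sup_{0\le F\le1}
\PP\big(|W_n(F)-W_m(F)|>a\big)=0 .
\]
\end{lemma}

\begin{proof}
The martingale $W_n(F)$ has the increments
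\[
\sum_x(w(n,x)-1)\,P\Big[F\prod_{j<n}w(j,\omega_j);\,\omega_n=x\Big].
\]
The coefficient of $w(n,x)-1$ lies between $0$ and $D\hW_{n-1}(x)$. So the
predictable bracket of $W(F)$ increases between times $m$ and $n$ by at most
\[
J_m=\Var(w)\sum_{k>m}\sum_x\big(D\hW_{k-1}(x)\big)^2 .
\]
Stop the martingale just before this increase exceeds $\eps$. Chebyshev's
inequality bounds the probability in the statement by
$\eps a^{-2}+\PP(J_m>\eps)$. By \eqref{overlap}, $J_m\to0$ a.s.
\end{proof}

We next set up a block construction in the manner of \cite{BD88}. For an even
integer $L$, let $T=L^2$ and
\[
B_i=\{x\in\Z^d:\ |x-iLe_1|_\infty\le L,\ x_1+\dots+x_d\text{ even}\},
\qquad i\in\Z .
\]
Given $s>0$, we call $B_i$ {\bf good} for $h$ if $h\ge s$ on at least half of its
sites.

\begin{lemma}\label{lem:block}
Assume weak disorder. There is an integer $M$ such that, for every $\eps>0$, one
can find $K,L_0>0$ with the following property. Suppose that
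\[
L\ge L_0,\qquad K\le rT\le2K,\qquad Te^{2K}\Psi(e^{2K}s)\le\eps s ,
\]
and that $B_0$ is good for a given $h$. Then $B_{-1}$ and $B_1$ are both good
for $\Phi_T(h)$ on an event which has probability at least $1-12\eps$ and
depends only on the $w(n,x)$ with $1\le n\le T$ and $|x|_\infty\le ML$.
\end{lemma}

\begin{proof}
Let $S=\{x\in B_0:h(x)\ge s\}$ and $\Gamma=[-ML,ML]^d$. Let $\bar u$ and $\bar V$
solve the nonlinear and the linear equation with initial condition $s\one_S$,
both being set to zero outside $\Gamma$ at each step. Then
$\bar u_T\le\Phi_T(h)$, and $\bar u_T$ depends only on the stated variables. Fix
$x\in B_{-1}\cup B_1$.

{\it Step 1: the linear solution.} Let $F$ be the indicator of the event that
$x+\omega$ stays in $\Gamma$ up to time $T$ and is in $S$ at time $T$. By
\eqref{linear},
\[
\bar V_T(x)\ \stackrel{\rm law}{=}\ s\,e^{rT}\,w\,W_{T-1}(F).
\]
We claim that there are $\kappa>0$ and $M$, depending only on $d$, such that for
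every fixed $m$ and all large $L$,
\begin{equation}\label{kappa}
P[F\mid\omega_1,\dots,\omega_m]\ge\kappa .
\end{equation}
Indeed, $x+\omega_m$ is within sup-distance $4L$ of every point of $S$, with the
right parity, and $|S|\ge cL^d$. By the local limit theorem, the conditional
probability of ending in $S$ is at least some $2\kappa$. The conditional
probability of leaving $\Gamma$ is at most $\kappa$ if $M$ is large.

It follows from \eqref{kappa} that $W_m(F)\ge\kappa W_m$. Since $\inf_jW_j>0$
a.s., we can choose $a\in(0,1)$ with
\[
\PP(w<a)+\PP\big(\kappa\inf\nolimits_jW_j<2a\big)\le\eps .
\]
Then choose $m$ such that the supremum in Lemma \ref{lem:bracket} is at most
$\eps$. Put $K=\log(2/a^2)$, and take $L_0$ so large that \eqref{kappa} holds and
$T>m$. With probability at least $1-2\eps$ we have $w\ge a$ and
$W_{T-1}(F)\ge a$. Hence $\PP(\bar V_T(x)<2s)\le2\eps$.

{\it Step 2: the loss.} Formula \eqref{duhamel} holds for $\bar V-\bar u$, with
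paths restricted to $\Gamma$. The argument of $g$ in it is at most
$e^{2K}sY_k(y)$, and it is independent of $\hW(k,y;T,x)$. By Lemma
\ref{lem:Psi},
\[
\E[\bar V_T(x)-\bar u_T(x)]\le Te^{2K}\Psi(e^{2K}s)\le\eps s .
\]
Together with Step 1 and Markov's inequality, this gives
$\PP(\bar u_T(x)<s)\le3\eps$. By Markov's inequality again, each of the two blocks
fails to be good for $\bar u_T$ with probability at most $6\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Fix $\pi<1$ such that, in oriented site percolation with parameter $\pi$ on
$\{(k,i):k+i\text{ even}\}$, an infinite open path starts at the origin with
probability at least $1/2$ \cite{D84}. By \cite{LSS97}, there is $\eps>0$ such
that every $2M$-dependent $\{0,1\}$-valued sequence with marginals at least
$1-12\eps$ dominates an i.i.d.\ sequence of density $\pi$. Take $K$ and $L_0$
from Lemma \ref{lem:block}.

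For small $r$ there is an even $L\ge L_0$ with $K\le rL^2\le2K$. If
$\Psi(s)\le crs$ with $c$ small enough, then the lemma applies at the level
$s'=e^{-2K}s$. Declare $(k,i)$ closed if $B_i$ is good for $u_{kT}$ and the
event of the lemma, shifted by $(kT,iLe_1)$, fails. Declare it open otherwise.
Given $\cG_{kT}$, row $k$ is $2M$-dependent with marginals at least $1-12\eps$.
Row by row, the open sites therefore dominate oriented percolation with parameter
$\pi$.

All blocks are good for $u_0\equiv1$, and goodness propagates along open paths.
For even $k$, an open path joins row $0$ to $(k,0)$ with probability at least
$1/2$, by time reversal. Hence $B_0$ is good for $u_{kT}$ with probability at
least $1/2$. Averaging over $B_0$ gives $\rho_{kT}\ge s'/4$, and we let
$k\to\infty$.
\end{proof}

\section{Loss of mass and the critical exponent}\label{sec:upper}

Consider \eqref{model} with $r=0$ and $u_0\equiv s$. The mass lost per site up
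to time $T$ is
\[
\cL_T(s)=\sum_{n=1}^T\E g(v_n(0))=s-\E u_T(0).
\]
All our upper bounds at weak disorder follow from the next inequality.

\begin{lemma}\label{lem:jensen}
For $r\ge0$ and $T\ge1$, the density $\rho=\rho(r)$ satisfies
\begin{equation}\label{balance}
\cL_T(\rho)\le(e^{rT}-1)\rho .
\end{equation}
\end{lemma}

\begin{proof}
Let $F_T(s)=\E\Phi_T(s)(0)$, computed with the growth rate $r$ and the constant
initial condition $s$. Take expectations in \eqref{duhamel}. As $v_k$ is
non-decreasing in $r$, we get $F_T(s)\le e^{rT}s-\cL_T(s)$.

Now start from $u_0\equiv1$. The field $u_k$ has the constant mean $\rho_k$ and
is independent of the later environment. By concavity of $\Phi_T$, we have
$\rho_{k+T}\le F_T(\rho_k)$. Since $F_T$ is continuous, $\rho\le F_T(\rho)$.
\end{proof}

\begin{lemma}\label{lem:loss}
Assume weak disorder and let $p>p^*$. For every $s\in(0,1]$ there is
$T\le C_p\log(2/s)$ such that $\cL_T(s)\ge c_p\,s^p$.
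\end{lemma}

\begin{proof}
Throughout, $r=0$. Let $\tilde u_n=\Phi_n(s\one_{\{0\}})$ and
\[
\Delta_n=\sum_x\big(s\hW_n(x)-\tilde u_n(x)\big).
\]
By subadditivity and translation invariance,
$\E\Phi_T(s)(0)\le\E\sum_x\tilde u_T(x)$, that is, $\cL_T(s)\ge\E\Delta_T$. Each
term of $\Delta_n$ is non-negative, and $\tilde u_n\le1$. So
$\Delta_n\ge s\hW_n(x)-1$ for every $x$. Moreover $\Delta_n$ is a
submartingale, because $sW_n$ is a martingale and $\sum_x\tilde u_n(x)$ is a
supermartingale. With $\hW^*_T=\max_{n\le T,\,x}\hW_n(x)$, Doob's inequality
gives
\begin{equation}\label{doob}
\cL_T(s)\ge\PP\big(\hW_T^*\ge2/s\big).
\end{equation}

By Theorem \ref{thm:tail}, there are $A>1$ and $n_0$ with
$\PP(\hW^*_{n_0}\ge A)\ge A^{-p}$. Restart the polymer at the first time, and at
a site, where $\hW$ reaches $A$. The strong Markov property and
$\hW_n(x)\ge\hW_k(y)\hW(k,y;n,x)$ yield, by induction,
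\[
\PP\big(\hW^*_{jn_0}\ge A^j\big)\ge A^{-jp}.
\]
Take $j=\lceil\log_A(2/s)\rceil$ and $T=jn_0$ in \eqref{doob}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $r>0$ be small. If $q<\infty$, then
$\cL_1(\rho)=\E g(w\rho)\ge g(\rho)\ge c\rho^q$, and \eqref{balance} gives
\begin{equation}\label{meanfield}
\rho(r)\le Cr^{1/(q-1)} .
\end{equation}
Next fix $p>p^*$ and apply Lemma \ref{lem:loss} with $s=\rho(r)$. By
\eqref{lower}, $T\le C_p\log(1/r)$, so that $rT\le1$ for small $r$. Then
\eqref{balance} gives
\[
\rho(r)^{p-1}\le C_p\,r\log(1/r).
\]
Let $p\downarrow p^*$ and combine this with \eqref{meanfield} and \eqref{lower}
to get the exponent. In particular $\rho(r)>0$ for small $r>0$, and
$\rho(r)\to0$ as $r\downarrow0$. The first assertion follows by monotonicity.
\end{proof}

\section{Estimates up to constants}\label{sec:sharp}

The case $q<p^*$ of Theorem \ref{thm:sharp} is contained in \eqref{lower} and
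\eqref{meanfield}. In this section we assume that we are in one of the two other
cases. Thus
\begin{equation}\label{cases}
1+2/d<p^*\le\min\{q,2\},\qquad\text{and }q=2\text{ if }p^*=2 .
\end{equation}
We prove that the true loss per unit time is of the order $\Psi(s)$ given by the
linear equation.

\begin{proposition}\label{prop:rate}
Assume weak disorder and \eqref{cases}. For small $s>0$ and
$T=\lceil s^{-1/(2d)}\rceil$,
\[
\cL_T(s)\ge c\,T\,\Psi(s).
\]
\end{proposition}

We first record two consequences of Theorem \ref{thm:llt}.

\begin{lemma}\label{lem:decay}
Let $1+2/d<p<p^*$ and $\gamma=\frac d2(p-1)-1>0$. Then, for $n\ge1$,
\[
\sum_x\E\hW_n(x)^p\le Cn^{-1-\gamma},\qquad
\E|W_\infty-W_n|^p\le Cn^{-\gamma}.
\]
\end{lemma}

\begin{proof}
By Theorem \ref{thm:llt}, the sites with $|x|\le n^{2/3}$ contribute at most
$C\sum_xP(\omega_n=x)^p\le Cn^{-1-\gamma}$. The other sites contribute at most
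$\E X^p$, where $X=\sum_{|x|>n^{2/3}}\hW_n(x)\le W_n$. We have
$\E X\le Ce^{-cn^{1/3}}$, and $X$ is bounded in $L^{p'}$ for $p<p'<p^*$. By
H\"older's inequality, $\E X^p$ decays faster than any power of $n$.

The variable $W_\infty-W_n$ is the sum, over $k>n$ and $x\in\Z^d$, of the
martingale differences $(w(k,x)-1)D\hW_{k-1}(x)$. As $p<2$, the inequality of von
Bahr and Esseen \cite{vBE65} bounds its $p$-th absolute moment by
$C\sum_{k\ge n}\sum_x\E\hW_k(x)^p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rate}]
Fix $p\in(1+2/d,p^*)$ so close to $p^*$ that $p+\gamma/(2d)>p^*$. Let $u,v,V$ be
the solutions with $r=0$ and initial condition $s\one_B$, where $B=[-2T,2T]^d$.
Up to time $T$ they vanish outside $[-3T,3T]^d$. For $z=(k,y)$ with
$1\le k\le T$, put $G_z=g(v_k(y))$, and let $N=\sum_zG_z$ be the total loss. By
monotonicity in the initial condition,
\begin{equation}\label{EN}
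\E N\le CT^d\cL_T(s).
\end{equation}

{\it Step 1: the linear solution has many peaks.} Let $T/2\le n\le T$. Since $g$
is convex and non-decreasing,
\[
2\Psi(s/4)\le\E g(swW_{n-1}/2)+\E g\big(sw|W_\infty-W_{n-1}|/2\big).
\]
By \eqref{gbound} and Lemma \ref{lem:decay}, the last term is at most
$Cs^pT^{-\gamma}=o(s^{p^*})$. Lemma \ref{lem:Psi} then gives
$\E g(sY_n(x)/2)\ge c\Psi(s)$ for small $s$. As $V_n(x)=sY_n(x)$ for
$|x|_\infty\le T$,
\begin{equation}\label{step1}
\sum_{n\le T}\sum_x\E g(V_n(x)/2)\ge c\,T^{d+1}\Psi(s).
\end{equation}

{\it Step 2: the peaks that are due to removed mass.} By \eqref{duhamel},
$V=v+R$, where
\[
R_n(x)=\sum_{z=(k,y),\ k<n}G_z\,\hW(k,y;n,x).
\]
By convexity and \eqref{gbound}, $g(V/2)\le g(v)+CR^p$. Minkowski's inequality
gives
\[
\Big(\sum_{n\le T}\sum_xR_n(x)^p\Big)^{1/p}\le\sum_zG_z\,\Xi_z,\qquad
\Xi_{(k,y)}^p=\sum_{n>k}\sum_x\hW(k,y;n,x)^p .
\]
The variable $\Xi_{(k,y)}$ is independent of $\cG_k$, and $\E\Xi_z^p\le C$ by
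Lemma \ref{lem:decay}.

Order the points $z$ by time first and then by space, and let
$N_z=1+\sum_{z'\le z}G_{z'}$. Choose $a>1$ such that $\alpha=a(p-1)<1$. Then
$\sum_zG_zN_z^{-a}\le\int_1^\infty t^{-a}dt$, and H\"older's inequality yields
\[
\Big(\sum_zG_z\Xi_z\Big)^p
\le\Big(\sum_zG_zN_z^{-a}\Big)^{p-1}\sum_zG_zN_z^{\alpha}\,\Xi_z^p
\le C\sum_zG_zN_z^{\alpha}\,\Xi_z^p .
\]
For $z=(k,y)$, the factor $G_zN_z^\alpha$ is $\cG_k$-measurable. Therefore, for
every $K\ge1$,
\begin{equation}\label{step2}
\sum_{n\le T}\sum_x\E g(V_n(x)/2)\le C\,\E[N(1+N)^\alpha]
\le CK^\alpha\,\E N+CK^{\alpha-1}\,\E[N^2;N>K],
\end{equation}
where $C$ does not depend on $K$.

{\it Step 3: large losses are rare.} The process
\[
M_n=\sum_xu_n(x)+\sum_{k\le n}\sum_yg(v_k(y))
\]
is a martingale with the increments $\sum_x(w(n,x)-1)Du_{n-1}(x)$. For small $s$
we have $M_0\le CsT^d\le1/2$. Since $N\le M_T$, we get $N\le2(M_T-M_0)$ on the
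event $\{N>1\}$. Hence
\[
\E[N^2;N>K]\le4\Var(M_T)\le C\sum_{n<T}\sum_x\E u_n(x)^2 .
\]
Now $u_n^2\le\min\{sY_n,1\}^2\le2g_2(sY_n)$, where $g_2(v)=v^2/(1+v)$ is the
loss associated with $f(v)=v/(1+v)$. Apply Lemma \ref{lem:Psi} to $g_2$. It
bounds $\E u_n(x)^2$ by $Cs^{p^*}$ if $p^*<2$, and by $Cs^2\log(1/s)$ if $p^*=2$.
Under \eqref{cases}, both bounds are at most $C\Psi(s)$. Thus
\begin{equation}\label{step3}
\E[N^2;N>K]\le CT^{d+1}\Psi(s).
\end{equation}

Combining \eqref{EN}--\eqref{step3}, we obtain
\[
c\,T^{d+1}\Psi(s)\le CK^\alpha T^d\cL_T(s)+CK^{\alpha-1}T^{d+1}\Psi(s).
\]
As $\alpha<1$, the last term is absorbed by the left-hand side when $K$ is a
large constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Under \eqref{cases} we have $p^*-1>2/d$, so \eqref{lower} gives
$\rho(r)\ge r^{d/2}$ for small $r$. Also $\rho(r)\to0$. Apply Proposition
\ref{prop:rate} with $s=\rho(r)$. Then $rT\le2r^{3/4}\le1$, and \eqref{balance}
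becomes $\Psi(\rho)\le Cr\rho$. By Lemma \ref{lem:Psi}, this matches
\eqref{lower}.
\end{proof}

\section{Strong disorder}\label{sec:strong}

In this section $d\ge1$, $\psi>0$, $r\in[\psi,\psi+1]$ and $u_0\equiv1$. We put
\[
U_n=Du_n,\qquad \ell_n=\E\log U_n(0).
\]
We have $U_n\le1$ and $f(v)\ge f(1)\min\{v,1\}$, so $\log U_n(0)$ is square
integrable. The sequence $\ell_n$ is non-increasing, because the law of $u_n$
decreases. We need two rough estimates. The first is of a standard type; see
\cite{AZ13} for finer results.

\begin{lemma}\label{lem:rough}
{\rm(a)} For $n\ge2$, $\E\log W_n\ge-\psi n-C\sqrt{n\log n}$.

\noindent{\rm(b)} If $\rho(r)>0$, then $\ell_n/n\to0$.
\end{lemma}

\begin{proof}
(a) By the Markov property, $W_{2n}/W_n$ is at most the maximum of $(2n+1)^d$
variables with the law of $W_n$. Using \eqref{conc} with
$t=\min\{1/2,\sqrt{(\log n)/n}\}$, we get
\[
\E\log W_{2n}\le2\,\E\log W_n+C\sqrt{n\log n}.
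\]
Divide by $2n$ and iterate along $2^jn$.

(b) Replace the environment at one time $k\le n$ by an independent copy $w'$.
The function $f$ is non-decreasing, and $f(av)\le af(v)$ for $a\ge1$. Hence
$\log U_n(0)$ changes by at most
$\max_{|y|_\infty\le n}|\log w(k,y)-\log w'(k,y)|$, whose second moment is at
most $C\log^2n$ for $n\ge2$. The Efron--Stein inequality gives
$\Var(\log U_n(0))\le Cn\log^2n$. On the other hand, $U_n\le1$ and
$\E U_n(0)\ge\rho$, so $\PP(U_n(0)\ge\rho/2)\ge\rho/2$. By Chebyshev's
inequality,
\[
0\ge\ell_n\ge\log(\rho/2)-C\sqrt{n/\rho}\,\log n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
{\it Step 1: the lower bound.} Let $\varphi(v)=\log(v/f(v))$. Then
$0\le\varphi(v)\le Cv^\theta$. Iterating \eqref{model}, with $t_j=k+n+1-j$, we
find
\[
U_{k+n}(0)=e^{rn}P\Big[U_k(\omega_n)\prod_{j=1}^n
w(t_j,\omega_j)\,e^{-\varphi(v_{t_j}(\omega_j))}\Big].
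\]
Let $\mu$ be the probability measure on paths whose density with respect to $P$
is proportional to $\prod_{j=1}^nw(t_j,\omega_j)$. It is independent of $U_k$,
and its normalizing constant $W$ has the law of $W_n$. By Jensen's inequality,
\[
\log U_{k+n}(0)\ge rn+\log W+\mu[\log U_k(\omega_n)]
-\sum_{j=1}^n\sum_{|y|_\infty\le n}\varphi(v_{t_j}(y)).
\]
For $t>k$ we have
$\E\varphi(v_t(y))\le C(e^r\rho_{t-1})^\theta\le C\rho_k^\theta$. Take
expectations, with $r=\psi+\delta$, and use Lemma \ref{lem:rough}(a):
\[
0\ge\ell_{k+n}-\ell_k\ge\delta n-C\sqrt{n\log n}-Cn^{d+1}\rho_k^\theta .
\]
Choose $n=\lceil C_1\delta^{-2}\log(1/\delta)\rceil$, with $C_1$ so large that
$C\sqrt{n\log n}\le\delta n/2$. Then $\rho_k^\theta\ge c\delta n^{-d}$ for every
$k$, which is the lower bound.

{\it Step 2: the upper bound.} Fix $n$. For $0\le k\le n$, let
\[
X_k=e^{r(n-k)}P\Big[U_k(\omega_{n-k})\prod_{j=1}^{n-k}w(n+1-j,\omega_j)\Big].
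\]
Then $X_n=U_n(0)$, and $X_0$ has the law of $e^{rn}W_n$. For $k\ge1$, let $a_k$ be
the probability on $\Z^d$ such that $a_k(y)$ is proportional to
\[
P\Big[\prod_{j=1}^{n-k}w(n+1-j,\omega_j);\ \omega_{n-k+1}=y\Big].
\]
It is independent of $v_k$. By \eqref{model} and $f\le1$,
\[
\frac{X_{k-1}}{X_k}=\frac{\sum_ya_k(y)v_k(y)}{\sum_ya_k(y)f(v_k(y))}
\ge1+\sum_ya_k(y)g(v_k(y)).
\]
Take logarithms, use their concavity, and sum over $k$. This gives
\begin{equation}\label{telescope}
rn+\E\log W_n-\ell_n\ge\sum_{k=1}^n\E\log\big(1+g(v_k(0))\big).
\end{equation}

To bound the summands, note that
\begin{equation}\label{mass}
\E g(v_k(0))=e^r\rho_{k-1}-\rho_k\ge(e^\psi-1)\rho_{k-1}.
\end{equation}
Choose $A$ with $e^{\psi+1}\E[w;w>A]\le(e^\psi-1)/2$. Since $g(v)\le v$ and
$w(k,0)$ is independent of $U_{k-1}(0)$, the event $\{w(k,0)>A\}$ contributes at
most $(e^\psi-1)\rho_{k-1}/2$ to the left-hand side of \eqref{mass}. On its
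complement $g(v_k(0))\le e^{\psi+1}A$, so that $\log(1+g)\ge cg$ there. Each
summand in \eqref{telescope} is therefore at least $c\rho(r)$.

If $\rho(r)>0$, divide \eqref{telescope} by $n$ and use Lemma
\ref{lem:rough}(b). We get $c\rho(r)\le r-\psi$. This is the upper bound. It
also shows that $\rho(\psi)=0$, and hence that $\rho(r)=0$ for $r\le\psi$.
\end{proof}

\section{Branching random walk in a Bernoulli environment}\label{sec:bern}

Let a particle at $(n,x)$ have a Poisson number of children with mean
$e^rw(n,x)$, and let each child move independently to a uniformly chosen
neighbour. Given the environment, the probabilities of having descendants after
$k$ generations satisfy \eqref{model}, with time reversed and
\[
f(v)=1-e^{-v},\qquad q=2 .
\]
So $\rho(r)$ is the survival probability, averaged over the environment.

Take $d\ge3$ and $\eta\in\{0,1\}$, with $0<\PP(\eta=1)<1/(2d)$. Then
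$\beta_c<\infty$ \cite{CSY03}. By \cite{JL24}, weak disorder holds at $\beta_c$,
$p^*(\beta_c)=1+2/d$, and $\psi>0$ for $\beta>\beta_c$. Since the environment has
finite support, $p^*>1+2/d$ for $\beta<\beta_c$ \cite{J23}. Finally,
$0<\beta_2<\beta_c$, and $p^*$ is larger than, equal to, or smaller than $2$
according as $\beta$ is smaller than, equal to, or larger than $\beta_2$
\cite{JL25a}. Our theorems give five regimes as $\delta=r-\psi\downarrow0$:
\[
\begin{array}{ll}
0<\beta<\beta_2: & \rho\asymp\delta,\\[2pt]
\beta=\beta_2: & \rho\asymp\delta/\log(1/\delta),\\[2pt]
\beta_2<\beta<\beta_c: & \rho\asymp\delta^{1/(p^*-1)},\quad
\text{with }1<1/(p^*-1)<d/2,\\[2pt]
\beta=\beta_c: & \rho=\delta^{d/2+o(1)},\\[2pt]
\beta>\beta_c: & \delta^{2d+1+o(1)}\le\rho\le C\delta .
\end{array}
\]
The linear law familiar from Galton--Watson processes thus fails already at
$\beta_2$, although the polymer is diffusive and the threshold is unchanged up to
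$\beta_c$.

The same change shows in the moments $m_k(r)=\lim_n\E u_n(0)^k$ of the quenched
survival probability.

\begin{proposition}
For $\psi<r\le\psi+1$ we have $m_2(r)\asymp r\rho(r)$. If $\beta>\beta_c$, then
$m_k(r)\asymp\rho(r)$ for each $k\ge1$.
\end{proposition}

\begin{proof}
We have $\E g(v_n(0))=e^r\rho_{n-1}-\rho_n\to(e^r-1)\rho$. Moreover
$cf(v)^2\le g(v)\le v^2$ and $\E v_n(0)^2\le C\,\E u_{n-1}(0)^2$. This proves the
first claim. If $\beta>\beta_c$, then $r\ge\psi>0$, and so $m_2\ge c\rho$. For
$u\in[0,1]$ and $a\in(0,1)$ we have $u^2\le au+a^{-k}u^k$. Taking $a=c/2$ gives
$m_k\ge c_k\rho$. The bound $m_k\le\rho$ is clear.
\end{proof}

In particular, $m_2/\rho^2$ stays bounded at the transition if and only if
$\beta<\beta_2$. The order of $\rho$ up to constants at $\beta_c$, and the value
of the exponent for $\beta>\beta_c$, remain open.

\small
\begin{thebibliography}{99}

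\bibitem{AP02} V. Ahlers, A. Pikovsky, Critical properties of the
synchronization transition in space-time chaos. {\it Phys. Rev. Lett.} 88 (2002),
254101.

\bibitem{AZ13} K. S. Alexander, N. Zygouras, Subgaussian concentration and rates
of convergence in directed polymers. {\it Electron. J. Probab.} 18 (2013), no. 5.

\bibitem{vBE65} B. von Bahr, C.-G. Esseen, Inequalities for the $r$th absolute
moment of a sum of random variables, $1\le r\le2$. {\it Ann. Math. Statist.} 36
(1965), 299--303.

\bibitem{B02} T. Birner, K. Lippert, R. M\"uller, A. K\"uhnel, U. Behn, Critical
behavior of nonequilibrium phase transitions to magnetically ordered states.
{\it Phys. Rev. E} 65 (2002), 046110.

\bibitem{BD88} M. Bramson, R. Durrett, A simple proof of the stability criterion
of Gray and Griffeath. {\it Probab. Theory Related Fields} 80 (1988), 293--298.

\bibitem{CSY03} F. Comets, T. Shiga, N. Yoshida, Directed polymers in a random
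environment: path localization and strong disorder. {\it Bernoulli} 9 (2003),
705--723.

\bibitem{CV06} F. Comets, V. Vargas, Majorizing multiplicative cascades for
directed polymers in random media. {\it ALEA} 2 (2006), 267--277.

\bibitem{CY06} F. Comets, N. Yoshida, Directed polymers in random environment are
diffusive at weak disorder. {\it Ann. Probab.} 34 (2006), 1746--1770.

\bibitem{CY11} F. Comets, N. Yoshida, Branching random walks in space-time random
environment: survival probability, global and local growth rates. {\it J.
Theoret. Probab.} 24 (2011), 657--687.

\bibitem{D84} R. Durrett, Oriented percolation in two dimensions. {\it Ann.
Probab.} 12 (1984), 999--1040.

\bibitem{GM13} O. Garet, R. Marchand, The critical branching random walk in a
random environment dies out. {\it Electron. Commun. Probab.} 18 (2013), no. 9.

\bibitem{GeM99} W. Genovese, M. A. Mu\~noz, Recent results on multiplicative
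noise. {\it Phys. Rev. E} 60 (1999), 69--78.

\bibitem{GMT96} G. Grinstein, M. A. Mu\~noz, Y. Tu, Phase structure of systems
with multiplicative noise. {\it Phys. Rev. Lett.} 76 (1996), 4376--4379.

\bibitem{HLMP97} H. Hinrichsen, R. Livi, D. Mukamel, A. Politi, Model for
nonequilibrium wetting transitions in two dimensions. {\it Phys. Rev. Lett.} 79
(1997), 2710--2713.

\bibitem{J23} S. Junk, Local limit theorem for directed polymers beyond the
$L^2$-phase. arXiv:2307.05097.

\bibitem{JL24} S. Junk, H. Lacoin, Strong disorder and very strong disorder are
equivalent for directed polymers. arXiv:2402.02562.

\bibitem{JL25a} S. Junk, H. Lacoin, The tail distribution of the partition
function for directed polymers in the weak disorder phase. {\it Comm. Math.
Phys.} 406 (2025); arXiv:2405.04335.

\bibitem{JL25b} S. Junk, H. Lacoin, Coincidence of critical points for directed
polymers for general environments and random walks. arXiv:2502.04113.

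\bibitem{KKMS23} D. Khoshnevisan, K. Kim, C. Mueller, S.-Y. Shiu, Phase analysis
for a family of stochastic reaction-diffusion equations. {\it Electron. J.
Probab.} 28 (2023).

\bibitem{L10} H. Lacoin, New bounds for the free energy of directed polymers in
dimension $1+1$ and $1+2$. {\it Comm. Math. Phys.} 294 (2010), 471--503.

\bibitem{L25} H. Lacoin, A short proof of diffusivity for the directed polymers
in the weak disorder phase. Preprint (2025).

\bibitem{LSS97} T. M. Liggett, R. H. Schonmann, A. M. Stacey, Domination by
product measures. {\it Ann. Probab.} 25 (1997), 71--95.

\bibitem{LW09} Q. Liu, F. Watbled, Exponential inequalities for martingales and
asymptotic properties of the free energy of directed polymers in a random
environment. {\it Stochastic Process. Appl.} 119 (2009), 3101--3132.

\bibitem{MCC05} M. A. Mu\~noz, F. Colaiori, C. Castellano, Mean-field limit of
systems with multiplicative noise. {\it Phys. Rev. E} 72 (2005), 056102.

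\bibitem{MH98} M. A. Mu\~noz, T. Hwa, On nonlinear diffusion with multiplicative
noise. {\it Europhys. Lett.} 41 (1998), 147--152.

\bibitem{OK20} B. Ottino-L\"offler, M. Kardar, Population extinction on a random
fitness seascape. {\it Phys. Rev. E} 102 (2020), 052106.

\bibitem{TGM97} Y. Tu, G. Grinstein, M. A. Mu\~noz, Systems with multiplicative
noise: critical behavior from KPZ equation and numerics. {\it Phys. Rev. Lett.}
78 (1997), 274--277.

\end{thebibliography}

\end{document}
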